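\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zn}{\Z[\tfrac1n]}
\newcommand{\Zh}{\Z[\tfrac12]}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}

\title{The first homology of $\mathrm{SL}_1$ of a division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a central division algebra of degree $n$ over an arbitrary field. We calculate all the eigenspaces for the action of $D^\times$ on the abelianization of $\SL_1(D)$, with $n$ inverted. The eigenspace of a character is zero unless the character comes from a valuation of $D$, and in that case it is the corresponding eigenspace of the multiplicative group of the centre of the residue algebra. Thus, away from $n$, the commutator subgroup of $\SL_1(D)$ is determined by valuations over every field, as was known for local and global fields. We prove the analogous theorem for anisotropic orthogonal groups, with $2$ inverted.
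\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The classical simplicity theorems for linear and orthogonal groups depend on the presence of unipotent elements, and they fail for anisotropic groups. In the examples discussed by Dieudonn\'e \cite[Chapter II]{dieudonne} and Artin \cite[Chapter V]{artin} the failure is caused by a valuation: the whole group is integral, and can be reduced modulo an ideal. It is a long-standing problem to decide how far valuations account for the normal subgroups of an anisotropic group over a general field. The first case of the problem is to find the commutator subgroup, that is, to calculate the first homology. The basic example is the group $\SL_1(D)$ of elements of reduced norm $1$ in a central division algebra $D$ over a field $F$.

Over $p$-adic fields this calculation was made by Riehm \cite{riehm}. Over number fields, Platonov and Rapinchuk, and Raghunathan, showed that the commutator subgroup of $\SL_1(D)$ is cut out by the finitely many valuations which extend to $D$ (see \cite[Chapter 9]{pr} and \cite{raghunathan}). The corresponding work on orthogonal groups begins with Kneser \cite{kneser}. These results are cases of the Margulis--Platonov conjecture (see \cite[Section 3]{survey}), of which a proof for all global fields has recently been announced \cite{openai}.

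Over general fields, the work of Segev \cite{segev}, Rapinchuk and Segev \cite{rs}, Rapinchuk, Segev and Seitz \cite{rss}, and Efrat, Rapinchuk and Segev \cite{ers} concerns the \emph{finite} quotients of $D^\times$. In particular, under hypotheses on the centre, a finite quotient whose commuting graph has diameter at least $4$ gives rise to a valuation. Finite quotients cannot detect a divisible subgroup of $\Ho_1(\SL_1(D),\Z)$, and to our knowledge even $\Ho_1(\SL_1(D),\Q)$ has not been described over general fields.

Our main theorem (Theorem \ref{thm:main}) solves this problem over every field, away from the primes dividing the degree $n$ of $D$. A valuation $w$ of $D$ has a residue division algebra, with centre $Z_w$ say. Reduction followed by the reduced norm is a homomorphism $\partial_w:\SL_1(D)\to Z_w^\times$. We prove that the resulting map
\[
\Ho_1(\SL_1(D),\Zn)\longrightarrow\prod_w Z_w^\times\otimes\Zn
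\]
is injective. More precisely, $D^\times$ acts on the left-hand side by conjugation, and every nonzero eigenspace for this action is carried isomorphically onto an eigenspace of a single factor on the right. For example, if $D$ is the generic symbol algebra of degree $n$ over $k(x,y)$, where $k=\overline{\mathbb{F}}_p$ and $p\nmid n$, we find that
\[
\Ho_1(\SL_1(D),\Zn)\cong\bigoplus_{\gamma}\big(k(t)^\times/k(t^n)^\times\big)\otimes\Zn,
\]
where $\gamma$ runs over the primitive vectors of $\Z^2$. From the case $n=2$ we deduce a theorem of the same kind for the commutator subgroup $\Omega(V)$ of the orthogonal group of any anisotropic quadratic space of dimension at least $3$, in characteristic different from $2$ (Theorem \ref{thm:orth}).

The method is taken from Hutchinson's calculation of $\Ho_3(\SL_2(\Q),\Zh)$ in \cite{hut:Q}. He treats one character $\chi$ at a time, by means of a local-global principle, and considers the elements $\ell$ with
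\[
\chi(\ell)\neq1\quad\text{and}\quad\chi(1-\ell)=1.
\]
The generators of the $\chi$-eigenspace are unchanged when their arguments are multiplied by $1-\ell$, and therefore also when they are translated by $\ell$. The eigenspace collapses as soon as $1$ lies in the additive group generated by these $\ell$ (\cite[Section 5]{hut:Q}). We show that the same passage from multiplicative to additive invariance can be made in a division ring. There are no prime numbers from which to choose $\ell$. Instead we prove that, when the eigenspace is nonzero, the additive group generated by all the $\ell$ is the maximal ideal of a valuation ring.

\begin{rem}
Two further ideas in the proof are due to others. The use of the fact that $x$ commutes with $1-x$, to control the image of a sum in a quotient of $D^\times$, comes from \cite{segev,rs,rss}. When the affine actions of Section \ref{sec:proof} have finite image, the commuting graph of the image is disconnected, and those papers already provide a valuation under their hypotheses. The construction of a valuation ring from the elements $\ell$ is modelled on the theory of rigid elements in commutative fields \cite{ware,aej}.
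\end{rem}

\begin{rem}
We do not calculate the torsion at primes dividing $n$. The injectivity statement is false over $\Z$: in Section \ref{sec:degree} we give a quaternion algebra for which every $\partial_w$ is trivial although $\SL_1(D)$ is not perfect.
\end{rem}

\subsection{Layout of the article}
Section \ref{sec:char} contains the local-global principle and the interpretation of eigenspaces by affine actions. Section \ref{sec:val} discusses the characters which come from valuations. The main theorem is stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}. In Section \ref{sec:app} we treat orthogonal groups and the two examples mentioned above.

\subsection{Notation}
We fix an integer $n\geq2$ and put $\Lambda=\Z[\frac1n,\zeta]$, where $\zeta$ is a primitive complex $n$th root of unity. A \emph{character} of a group is a homomorphism to $\langle\zeta\rangle\subset\Lambda^\times$. Note that $\chi(g)-1$ is a unit of $\Lambda$ whenever $\chi(g)\neq1$.

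If $X$ is a $\Lambda[G]$-module and $\chi$ is a character of $G$, the \emph{$\chi$-eigenspace} $X_\chi$ is the quotient of $X$ by the submodule generated by the elements $gx-\chi(g)x$. If $M$ is a $\Lambda$-module, $M(\chi)$ denotes $M$ with $G$ acting through $\chi$.

\section{Characters and affine actions}\label{sec:char}

\subsection{The action of the multiplicative group}
Let $D$ be a central division algebra of degree $n$ over $F$. Conjugation makes $\Ho_1(\SL_1(D),\Z)$ a module over
\[
\G_D:=D^\times/F^\times\SL_1(D)\cong\Nrd(D^\times)/(F^\times)^n,
\]
an abelian group annihilated by $n$. We will use the following standard consequence of Wedderburn's factorization theorem (see \cite{draxl}):
\begin{equation}\label{eq:wedd}
x^n\equiv\Nrd(x)\pmod{[D^\times,D^\times]}\qquad\text{for all }x\in D^\times.
\end{equation}
It shows that $\Nrd$ induces an isomorphism $\Ho_1(D^\times,\Zn)\cong F^\times\otimes\Zn$.

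\begin{lem}\label{lem:triv}
The module $\Ho_1(\SL_1(D),\Zn)$ has zero $\G_D$-coinvariants.
\end{lem}

\begin{proof}
Let $S$ be the image of $\SL_1(D)$ in $D^\times/F^\times$. The kernel of $\SL_1(D)\to S$ is annihilated by $n$, so it suffices to treat $S$. In the exact sequence
\[
\Ho_2(\G_D,\Zn)\to\Ho_1(S,\Zn)_{\G_D}\to\Ho_1(D^\times/F^\times,\Zn)
\]
the first term vanishes because $\G_D$ is abelian and annihilated by $n$. The last term vanishes by \eqref{eq:wedd}.
\end{proof}

\subsection{The local-global principle}
For $n=2$ the following principle is that of \cite[Section 2.6]{hut:Q}.

\begin{prop}\label{prop:lg}
Let $\G$ be an abelian group annihilated by $n$.
\begin{enumerate}
\item For every $\Lambda[\G]$-module $X$, the map $X\to\prod_\chi X_\chi$ is injective. Its projection to any finite set of factors is surjective.
\item A map of $\Lambda[\G]$-modules which is bijective on all eigenspaces is bijective.
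\end{enumerate}
\end{prop}

\begin{proof}
For a finite subgroup $B\subset\G$ let $e_{B,\chi}=|B|^{-1}\sum_{b\in B}\chi(b)^{-1}b$. Then $X_\chi$ is the direct limit of the modules $e_{B,\chi}X$, the transition maps being given by these idempotents. Hence $X\mapsto X_\chi$ is exact, and $x$ vanishes in $X_\chi$ if and only if $e_{B,\chi}x=0$ for some $B$.

Let $x\neq0$. For each $B$, the set of characters $\chi$ with $e_{B,\chi}x\neq0$ is closed in the compact character group of $\G$. It is nonempty, because the idempotents of the characters of $B$ sum to $1$ and each such character extends to $\G$. These sets decrease as $B$ increases, so they have a common point. This proves injectivity. Finitely many distinct characters remain distinct on some $B$, and the corresponding idempotents give the surjectivity.

For (2), apply exactness and (1) to the kernel and cokernel.
\end{proof}

\subsection{Affine actions}\label{sec:affine}
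Let $G$ be any group and let $\chi$ be a nontrivial character of $G$, with kernel $T$. Let $M$ be a $\Lambda$-module.

\begin{lem}\label{lem:dual}
Let $G_0\subset T$ be a normal subgroup of $G$ with $G/G_0$ abelian. Restriction of cocycles gives an isomorphism, natural in $M$,
\[
\Ho^1(G,M(\chi))\cong\Hom_\Lambda\big(\Ho_1(G_0,\Lambda)_\chi,M\big).
\]
\end{lem}

\begin{proof}
An element $g\notin T$ acts on $\Ho^i(G/G_0,M(\chi))$ both trivially and as multiplication by $\chi(g)$. So these groups vanish for all $i$. The result now follows from the inflation-restriction sequence.
\end{proof}

A cocycle $c:G\to M(\chi)$ determines an action $\rho$ of $G$ on the set $M$ by
\[
\rho(g)m=\chi(g)m+c(g).
\]
The subgroup $T$ acts by translations. Each $g\notin T$ has exactly one fixed point, namely
\[
\phi(g):=(1-\chi(g))^{-1}c(g).
\]
We write $N$ for the kernel of $\rho$, and we call $c$ \emph{essential} if it is not a coboundary, that is, if $G$ has no fixed point in $M$. By Lemma \ref{lem:dual} with $G_0=T$, this is equivalent to $N\neq T$.

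\begin{lem}\label{lem:fix}
With this notation:
\begin{enumerate}
\item If $g\notin T$ and $\rho(g')$ commutes with $\rho(g)$, then $g'$ fixes $\phi(g)$.
\item An element of $T$ with a fixed point lies in $N$. So does any element of $G$ with two fixed points.
\item If $h\in T\setminus N$ and $\rho(g)$ commutes with $\rho(h)$, then $g\in T$.
\item If $c$ is essential, then every $g\notin T$ has a conjugate with a different fixed point, and the centre of $G$ lies in $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Statements (1) and (2) are immediate, and (3) follows from them. For (4), take $h\in T\setminus N$. Then $\phi(hgh^{-1})=\phi(g)+c(h)\neq\phi(g)$, and a central element fixes both of these points.
\end{proof}

\section{Division rings with a valuation}\label{sec:val}

\subsection{Valuative characters}
Let $D$ be any division ring. By a \emph{valuation ring} of $D$ we mean a subring $\OO$ which is stable under conjugation and contains $x$ or $x^{-1}$ for every $x\in D^\times$. Its non-units form the unique maximal ideal $\MM$, and $\bar D=\OO/\MM$ is a division ring. The associated \emph{valuation} is the map $w$ from $D^\times$ to the totally ordered group $\Gamma_w=D^\times/\OO^\times$.

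For a nontrivial character $\chi$ of $D^\times$ with kernel $T$, we put
\begin{align*}
L_\chi&:=\{\ell\in D^\times\mid \ell\notin T,\ 1-\ell\in T\},\\
\MM_\chi&:=\text{the additive subgroup of $D$ generated by $L_\chi$},\\
\OO_\chi&:=\{x\in D\mid x\MM_\chi\subset\MM_\chi\}.
\end{align*}
All three are stable under conjugation, and $\OO_\chi$ is a subring. We call a character \emph{valuative} if it is nontrivial, but trivial on the units of some valuation ring.

\begin{prop}\label{prop:canon}
If $\chi$ is valuative, then $\OO_\chi$ is the largest valuation ring on whose units $\chi$ is trivial. Its maximal ideal is $\MM_\chi$.
\end{prop}

\begin{proof}
Let $\OO$ be a valuation ring with $\OO^\times\subset T$. If $x\in D^\times\setminus T$, then $x$ or $x^{-1}$ lies in $\MM$. In the first case $\chi(1-x)=1$, and in the second $\chi(1-x)=\chi(x)$. Hence $L_\chi$ is the set of nonzero elements of $\MM$ outside $T$.

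Let $\ell\in L_\chi$. If $x\in\OO^\times$ then $x\ell\in L_\chi$, while if $x\in\MM$ then $x\ell=(1+x)\ell-\ell\in\MM_\chi$. So $\OO\subset\OO_\chi$. Thus $\OO_\chi$ is a valuation ring, and its maximal ideal $\MM'$ lies in $\MM$. Since $\MM_\chi\subset\MM$ is a proper left ideal of $\OO_\chi$, we have $\MM_\chi\subset\MM'$.

Suppose that $x\in\MM\setminus\MM_\chi$. Then $x\in T$. For $\ell\in L_\chi$ we have $x\notin\OO\ell$, so that $\ell x^{-1}\in\MM$. Therefore $\ell x^{-1}$ and its conjugate $x^{-1}\ell$ belong to $L_\chi$. It follows that $x^{-1}\in\OO_\chi$. This proves $\MM'=\MM_\chi$.

Finally, if $x\in D^\times\setminus T$ then $x$ or $x^{-1}$ lies in $L_\chi\subset\MM'$, so $x$ is not a unit of $\OO_\chi$.
\end{proof}

\subsection{The residue homomorphisms}
Now let $D$ have degree $n$ over its centre $F$. Let $w$ be a valuation of $D$, and let $v$ be its restriction to $F$, with residue field $\bar F$. We recall two facts (see \cite{tw} and \cite{morandi}). The group $\Gamma_w$ is abelian and, written additively, satisfies $n\,w(x)=v(\Nrd x)$. By Ostrowski's theorem for division algebras, $[\bar D:\bar F]$ divides $n^2$.

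The first fact shows that $\SL_1(D)\subset\OO^\times$. Writing $Z_w$ for the centre of $\bar D$, we obtain a homomorphism
\[
\partial_w:\SL_1(D)\to Z_w^\times,\qquad s\mapsto\Nrd_{\bar D}(\bar s).
\]
The second shows that the degree of $\bar D$ over $Z_w$ divides $n$. So by \eqref{eq:wedd}, applied to $\bar D$, the reduced norm gives an isomorphism
\begin{equation}\label{eq:nrd}
\Ho_1(\bar D^\times,\Lambda)\cong Z_w^\times\otimes\Lambda.
\end{equation}

The group $D^\times$ acts on $\bar D$ by conjugation, and both maps are equivariant. Since $F^\times$ and $\OO^\times$ act trivially on $Z_w$, the action on $Z_w$ factors through $\G_D$. We will say that $w$ is \emph{active} if this action on $Z_w$ is nontrivial.

\section{The group $\SL_1(D)$}\label{sec:main}

We regard characters of $\G_D$ as characters of $D^\times$. For a valuative character $\chi$, let $w(\chi)$ denote the valuation with ring $\OO_\chi$. Our main theorem is the following.

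\begin{thm}\label{thm:main}
Let $D$ be a central division algebra of degree $n$ over any field, and let $\chi$ be a character of $\G_D$.
\begin{enumerate}
\item If $\chi$ is not valuative, then $\Ho_1(\SL_1(D),\Lambda)_\chi=0$.
\item If $\chi$ is valuative, then $\partial_{w(\chi)}$ induces an isomorphism
\[
\Ho_1(\SL_1(D),\Lambda)_\chi\cong\big(Z_{w(\chi)}^\times\otimes\Lambda\big)_\chi.
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:inj}
The homomorphism
\[
(\partial_w)_w:\Ho_1(\SL_1(D),\Zn)\longrightarrow\prod_{w\ \mathrm{active}}Z_w^\times\otimes\Zn
\]
is injective. In other words, for $s\in\SL_1(D)$ the following are equivalent:
\begin{enumerate}
\item $s^{n^r}\in[\SL_1(D),\SL_1(D)]$ for some $r\geq0$.
\item For every active $w$, the order of $\partial_w(s)$ divides a power of $n$.
\end{enumerate}
\end{cor}

\begin{proof}
The right-hand side in Theorem \ref{thm:main}(2) is zero unless $w(\chi)$ is active. So an element of the kernel vanishes in every eigenspace. Since $\Lambda$ is free over $\Zn$, the element is zero by Proposition \ref{prop:lg}.
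\end{proof}

\begin{cor}\label{cor:zero}
We have $\Ho_1(\SL_1(D),\Zn)=0$ if and only if $D^\times$ acts trivially on $Z_w^\times\otimes\Zn$ for every valuation $w$ of $D$.
\end{cor}

\begin{proof}
If all these actions are trivial, then all eigenspaces vanish. Conversely, for $g\in D^\times$ and $u\in\OO^\times$ we have $\partial_w(gug^{-1}u^{-1})=g(z)/z$, where $z=\Nrd_{\bar D}(\bar u)$. By \eqref{eq:nrd}, the elements $z$ span $Z_w^\times\otimes\Zn$.
\end{proof}

\begin{exa}
Let $F$ be a global field. The nontrivial valuations of $D$ correspond to the finitely many nonarchimedean places $v$ at which $D$ remains a division algebra. If $v$ has residue field $\mathbb{F}_{q_v}$, then $Z_w=\mathbb{F}_{q_v^n}$, on which $D^\times$ acts through the full Galois group. The theorem gives
\[
\Ho_1(\SL_1(D),\Zn)\cong\bigoplus_v\big(\mathbb{F}_{q_v^n}^\times/\mathbb{F}_{q_v}^\times\big)\otimes\Zn,
\]
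in agreement with \cite{riehm,pr,raghunathan}.
\end{exa}

\section{Proof of the Main Theorem}\label{sec:proof}

We will deduce Theorem \ref{thm:main} from a statement which needs no assumption on the dimension.

\begin{thm}\label{thm:cocycle}
Let $D$ be a division ring, $\chi$ a nontrivial character of $D^\times$ and $M$ a $\Lambda$-module. If $c:D^\times\to M(\chi)$ is an essential cocycle, then $\chi$ is valuative and $1+\MM_\chi$ acts trivially in the associated affine action.
\end{thm}

Fix such a cocycle. We use the notation $T,N,\rho,\phi$ of Section \ref{sec:affine}, and write $L$ for $L_\chi$. The condition $x\notin T$ is always understood to include $x\neq0$. By Lemma \ref{lem:fix}(4), $-1\in N$.

Addition in $D$ enters through the following observation. For $x,y\in D^\times$,
\begin{equation}\label{eq:comm}
x+y\in N\ \Longrightarrow\ \rho(x)\text{ and }\rho(y)\text{ commute}.
\end{equation}
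Indeed, if $u=x+y$, then $u^{-1}x$ commutes with $u^{-1}y=1-u^{-1}x$.

\begin{lem}\label{lem:nonempty}
The set $L$ is nonempty, and $1-\ell\in N$ for all $\ell\in L$.
\end{lem}

\begin{proof}
If $L$ is empty, then $1-h\in T$ for all $h\in T\setminus\{1\}$. So $T\cup\{0\}$ is a proper division subring of $D$ which is stable under conjugation. By the Cartan--Brauer--Hua theorem \cite[(13.17)]{lam}, such a subring is central. This gives $T\subset N$, although $c$ is essential.

If $\ell\in L$, then $1-\ell$ lies in $T$ and fixes $\phi(\ell)$. So it lies in $N$.
\end{proof}

\begin{lem}\label{lem:factor}
For every $\ell\in L$ there are $b,d\in L$ with
\[
1-\ell=(1-b)(1-d),\qquad\phi(b)\neq\phi(\ell),\qquad\phi(d)\neq\phi(\ell).
\]
\end{lem}

\begin{proof}
Choose a conjugate $b$ of $\ell$ with $\phi(b)\neq\phi(\ell)$. Then $\ell^{-1}b\in T\setminus N$, so $1-\ell^{-1}b\in T$ by Lemma \ref{lem:fix}(3). Hence $\ell-b\notin T$.

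The point $\phi(\ell-b)=\phi(b-\ell)$ differs from at least one of $\phi(\ell)$ and $\phi(b)$. The statement of the lemma is invariant under conjugation, so we may interchange $\ell$ and $b$ and assume that $\phi(\ell-b)\neq\phi(\ell)$.

Put $d=(1-b)^{-1}(\ell-b)$. Then $(1-b)(1-d)=1-\ell$, so $1-d\in N$. Since $\rho(d)=\rho(\ell-b)$, we have $d\in L$ and $\phi(d)\neq\phi(\ell)$.
\end{proof}

The next lemma and its corollary are the counterparts of \cite[Lemma 5.4 and Corollary 5.6]{hut:Q}.

\begin{lem}\label{lem:mult}
For every $\ell\in L$ we have $(1-\ell)L=L$.
\end{lem}

\begin{proof}
Put $u=1-\ell\in N$ and let $a\notin T$. We must show that $a\in L$ if and only if $u^{-1}a\in L$.

Suppose first that $\phi(a)\neq\phi(\ell)$, and consider the nonzero element
\[
e=1-\ell-a=u(1-u^{-1}a).
\]
If $a\in L$, then $e+a$ and $e+\ell$ both lie in $N$. By \eqref{eq:comm}, $e$ fixes both $\phi(a)$ and $\phi(\ell)$. Hence $e\in N$, and $u^{-1}a\in L$.

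Conversely, if $u^{-1}a\in L$, then $(1-a)+(-\ell)=e\in N$. So $1-a$ fixes $\phi(\ell)$ by \eqref{eq:comm}. It also fixes $\phi(a)$, since it commutes with $a$. Hence $1-a\in N$, and $a\in L$.

Suppose now that $\phi(a)=\phi(\ell)$. With $b,d$ as in Lemma \ref{lem:factor} we have $u^{-1}a=(1-d)^{-1}(1-b)^{-1}a$. Multiplication by an element of $N$ does not alter fixed points, so two applications of the first case complete the proof.
\end{proof}

\begin{cor}\label{cor:add}
We have $1+\MM_\chi\subset N$. In particular $1\notin\MM_\chi$.
\end{cor}

\begin{proof}
Let $E\subset N$ be the group generated by the elements $1-\ell$, $\ell\in L$. Then $EL=L$ by Lemma \ref{lem:mult}. For $u\in E$ and $\ell\in L$ it follows that
\[
u-\ell=u(1-u^{-1}\ell)\in E.
\]
Moreover $x=-(1-\ell)^{-1}\ell$ lies in $L$, because $1-x=(1-\ell)^{-1}$. Hence $-\ell=(1-\ell)x\in L$. Thus $E$ is stable under translation by $\MM_\chi$, and $1+\MM_\chi\subset E$. The last statement holds because $0\notin E$.
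\end{proof}

\begin{lem}\label{lem:bound}
If $z\in D^\times$ and $1-z\notin T$, then $z^{-1}\in\OO_\chi$.
\end{lem}

\begin{proof}
Let $p=\phi(1-z)$. Note that $z$ fixes $p$. We must show that $y:=z^{-1}\ell$ lies in $\MM_\chi$ for every $\ell\in L$. By Lemmas \ref{lem:factor} and \ref{lem:mult}, $\ell=b+(1-b)d$ is a sum of two elements of $L$ whose fixed points differ from $\phi(\ell)$. We may therefore assume that $\phi(\ell)\neq p$.

Suppose first that $y\notin T$. We have
\[
(1-z)+z(1-y)=1-\ell\in N.
\]
By \eqref{eq:comm}, $z(1-y)$ fixes $p$, and hence so does $1-y$. If $1-y\notin T$, then $p=\phi(1-y)$ is fixed by $y$, and so by $\ell=zy$, contrary to our assumption. Thus $1-y\in T$, and $y\in L$.

Suppose now that $y\in T$. Put $z'=z(z-1)^{-1}$. Then $1-z'=(1-z)^{-1}$ lies outside $T$ and has fixed point $p$. Furthermore
\[
z'^{-1}\ell=\ell-y=(z-1)y\notin T.
\]
The first case, applied to $z'$, gives $\ell-y\in L$. So $y\in\MM_\chi$.
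\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
By Corollary \ref{cor:add}, it remains to prove that $\chi$ is valuative. Lemma \ref{lem:bound} shows that
\begin{equation}\label{eq:dich}
z\notin T,\ z\notin L\ \Longrightarrow\ z^{-1}\in\OO_\chi.
\end{equation}
If $\ell\in L$ then $1-\ell^{-1}=-\ell^{-1}(1-\ell)\notin T$, so the same lemma gives $L\subset\OO_\chi$. Thus $\OO_\chi$ contains $z$ or $z^{-1}$ whenever $z\notin T$.

Let $x\in T$ with $x\notin\OO_\chi$. There is some $\ell\in L$ with $x\ell\notin\MM_\chi$. By \eqref{eq:dich}, $(x\ell)^{-1}\in\OO_\chi$, and hence $x^{-1}=\ell(x\ell)^{-1}\in\OO_\chi$. So $\OO_\chi$ is a valuation ring. Its maximal ideal $\MM$ contains the left ideal $\MM_\chi$, which is proper by Corollary \ref{cor:add}.

Suppose that $\OO_\chi$ has a unit $z\notin T$. By \eqref{eq:dich}, every $y\in\MM$ with $y\notin T$ lies in $L$. If $y\in\MM\cap T$, then $y=z(z^{-1}y)\in zL\subset\MM_\chi$. Hence $\MM=\MM_\chi$ and $1+\MM\subset N$. The restrictions of $\chi$ and $c$ to $\OO_\chi^\times$ therefore descend to a nontrivial character and a cocycle of $\bar D^\times$.

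This cocycle is essential: for $h\in T\setminus N$, the commutator $zhz^{-1}h^{-1}$ is a unit which acts as translation by $(\chi(z)-1)c(h)\neq0$. Applying Lemma \ref{lem:nonempty} to the division ring $\bar D$, we find a unit of $\OO_\chi$ which belongs to $L$. This contradicts $L\subset\MM$. So $\chi$ is trivial on $\OO_\chi^\times$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The trivial character is dealt with by Lemma \ref{lem:triv}. Let $\chi$ be nontrivial. By Lemma \ref{lem:dual}, the module $\Ho_1(\SL_1(D),\Lambda)_\chi$ represents the functor $M\mapsto\Ho^1(D^\times,M(\chi))$. If $\chi$ is not valuative, this functor is zero by Theorem \ref{thm:cocycle}.

If $\chi$ is valuative, put $G=D^\times/(1+\MM_\chi)$. The inflation map
\[
\Ho^1(G,M(\chi))\to\Ho^1(D^\times,M(\chi))
\]
is injective, and it is surjective by Theorem \ref{thm:cocycle}. By Proposition \ref{prop:canon}, $G$ contains the multiplicative group $\bar D^\times$ of the residue algebra of $w(\chi)$, with abelian quotient $\Gamma_{w(\chi)}$. So the left-hand functor is represented by $\Ho_1(\bar D^\times,\Lambda)_\chi$. Both identifications are given by restriction of cocycles. It follows that reduction induces an isomorphism
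\[
\Ho_1(\SL_1(D),\Lambda)_\chi\cong\Ho_1(\bar D^\times,\Lambda)_\chi.
\]
Now apply \eqref{eq:nrd}.
\end{proof}

\begin{rem}
The only property of $\chi$ used in proving Theorem \ref{thm:cocycle} is that each $\chi(g)-1$ is zero or invertible. So the same proof applies to any homomorphism with nonabelian image from the multiplicative group of a division ring to the affine group of a line over a field.
\end{rem}

\section{Some related calculations}\label{sec:app}

\subsection{Anisotropic orthogonal groups}
Let $(V,q)$ be an anisotropic quadratic space of finite dimension at least $3$ over a field $F$ of characteristic different from $2$. The group $\Or(V)$ is generated by the reflections $\tau_x$, $x\in V\setminus\{0\}$. So its commutator subgroup $\Omega(V)$ has quotient of exponent $2$. We take $n=2$ and $\Lambda=\Zh$.

An \emph{isolated plane} is a pair $(v,P)$, where $v$ is a valuation of $F$ and $P\subset V$ is a plane, such that:
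\begin{enumerate}
\item $q|_P$ is similar to the norm form of a quadratic extension $K/F$, and $v$ extends to $K$ with separable quadratic residue extension $\bar K/\bar F$.
\item $v(q(x))\neq v(q(y))$ for all nonzero $x\in P$ and $y\in P^\perp$.
\end{enumerate}

Given such a pair, rescale $q$ so as to identify $P$ with $K$ and its norm form. Let $\OO_K$ be the valuation ring of $K$, and let $\pi:V\to P$ be the orthogonal projection. By (2),
\[
v(q(x+y))=\min\{v(q(x)),v(q(y))\}\qquad(x\in P,\ y\in P^\perp).
\]
Let $g\in\Or(V)$ and $0\neq a\in\OO_K$, and write $ga=x+y$ in this way. Then $v(q(x))=v(q(a))$ and $v(q(y))>v(q(a))\geq0$. Hence $\pi g$ induces an isometry $r(g)$ of the norm form of $\bar K$. For any $g'\in\Or(V)$ we have $v(q(\pi g'y))\geq v(q(y))>0$, and so $r(g'g)=r(g')r(g)$. We obtain a homomorphism
\[
r=r_{v,P}:\Or(V)\to\bar K^1\rtimes\operatorname{Gal}(\bar K/\bar F),
\]
where $\bar K^1$ is the group of elements of norm $1$. By Hilbert's Theorem 90, $r$ is surjective already on $\Or(P)$.

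Let $\chi_{v,P}$ be the character of $\Or(V)$ given by the second component of $r$. The group $r(\Omega(V))$ consists of the squares in $\bar K^1$, so $r$ induces a surjection
\begin{equation}\label{eq:orth}
\Ho_1(\Omega(V),\Zh)_{\chi_{v,P}}\to\bar K^1\otimes\Zh.
\end{equation}

\begin{thm}\label{thm:orth}
If $\chi$ is a character of $\Or(V)$ with $\Ho_1(\Omega(V),\Zh)_\chi\neq0$, then there is an isolated plane $(v,P)$ such that $\chi=\chi_{v,P}$ and \eqref{eq:orth} is an isomorphism. Consequently the maps $r_{v,P}$ induce an injection
\[
\Ho_1(\Omega(V),\Zh)\longrightarrow\prod_{(v,P)}\bar K^1\otimes\Zh.
\]
\end{thm}

\begin{proof}
The second statement follows from the first by Proposition \ref{prop:lg}. The eigenspace of the trivial character is zero, by the exact sequence used in Lemma \ref{lem:triv}.

Suppose that $M=\Ho_1(\Omega(V),\Zh)_\chi\neq0$. By Lemma \ref{lem:dual}, the natural map $\Omega(V)\to M$ extends to an essential cocycle on $\Or(V)$. Let $\rho$ be the associated action. A reflection in the kernel of $\chi$ acts trivially, since $M$ has no $2$-torsion. As there is no global fixed point, there are reflections $\tau_u,\tau_{u'}$ outside the kernel of $\chi$ with different fixed points. Let $P$ be the plane spanned by $u$ and $u'$.

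\textit{Reduction to quaternion algebras.}
We use the standard description of rotation groups in dimensions $2$ and $3$ by even Clifford algebras $C_0$ (see \cite[Chapter V]{artin}). A product $ab$ of two vectors has norm $q(a)q(b)$ and gives the rotation $\tau_a\tau_b$. The algebra $K=C_0(P)=uP$ is a quadratic field extension of $F$, with involution $\sigma$ say, and $\operatorname{SO}(P)=K^\times/F^\times$. When $P$ is identified with $K$ by $x\mapsto ux$, the element $k\in K^\times$ acts as multiplication by $\sigma(k)/k$.

The abelian group $\operatorname{SO}(P)$ contains $\tau_u\tau_{u'}$, which acts on $M$ as a nontrivial translation. By Lemma \ref{lem:fix}(3), $K^\times$ acts on $M$ by translations, through a nonzero homomorphism $c_K:K^\times/F^\times\to M$. Note that
\begin{equation}\label{eq:cK}
c_K(\sigma(k))=-c_K(k),\qquad c_K(\sigma(k)/k)=-2c_K(k).
\end{equation}

Let $0\neq y\in P^\perp$. Since $\tau_y$ commutes with $\tau_u$ and $\tau_{u'}$, it acts trivially on $M$. The algebra $D_y=C_0(P\perp Fy)$ is a quaternion division algebra containing $K$, and $D_y^\times/F^\times=\operatorname{SO}(P\perp Fy)$. On $D_y^\times$ the character $\chi$ is nontrivial and our cocycle is essential. Theorem \ref{thm:cocycle} and Proposition \ref{prop:canon} give a valuation $w_y$ of $D_y$ such that $\chi$ is trivial on units, and such that units congruent to $1$ act trivially on $M$. Let $v_y$ be its restriction to $F$. For $0\neq x\in P$ we have $\chi(ux)=1$ and $\chi(uy)=-1$, so $w_y(ux)\neq w_y(uy)$. Taking norms,
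\begin{equation}\label{eq:sep}
v_y(q(x))\neq v_y(q(y)).
\end{equation}

\textit{Construction of the valuation.}
Let $\OO_y$ be the valuation ring of $w_y|_K$, with maximal ideal $\MM_y$. Then $c_K(1+\MM_y)=0$. Conjugation by $uy$ induces $\sigma$ on $K$, so $\OO_y$ is $\sigma$-stable. Observe that $\sigma(k)/k$ is a unit in every $\sigma$-stable valuation ring, because $\sigma$ inverts it.

We claim that the rings $\OO_y$ form a chain. Suppose that $\OO_y$ and $\OO_{y'}$ are incomparable, and let $\OO'$ be the $\sigma$-stable valuation ring which they generate. Their images in the residue field of $\OO'$ are independent valuation rings. The approximation theorem \cite[Theorem 2.4.1]{ep} then gives $\OO'^\times=(1+\MM_y)(1+\MM_{y'})$. So $c_K$ vanishes on $\OO'^\times$, and \eqref{eq:cK} gives $c_K=0$. This contradiction proves the claim.

Thus $\OO_K=\bigcap_y\OO_y$ is a $\sigma$-stable valuation ring with maximal ideal $\MM_K=\bigcup_y\MM_y$, and $c_K(1+\MM_K)=0$. Let $v$ be the corresponding valuation of $F$. By \eqref{eq:cK}, $c_K$ induces a nonzero homomorphism $\bar K^\times\to M$ which changes sign under $\sigma$. So $\sigma$ acts nontrivially on $\bar K$, and $\bar K/\bar F$ is separable quadratic. Since every $v_y$ is a coarsening of $v$, \eqref{eq:sep} shows that $(v,P)$ is an isolated plane.

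\textit{Comparison of $\rho$ and $r$.}
The kernel of $r$ on $\Or(P)$ consists of the multiplications by elements $\sigma(k)/k\in1+\MM_K$. These act trivially on $M$ by \eqref{eq:cK}. So there is an action $\bar\rho$ of $\bar K^1\rtimes\operatorname{Gal}(\bar K/\bar F)$ on $M$ with $\rho=\bar\rho\circ r$ on $\Or(P)$. We check that this equality holds on all reflections. Both sides are trivial on $\tau_y$ for $y\in P^\perp$, so consider $\tau_{x+y}$ with $x\in P$ and $y\in P^\perp$ both nonzero. For $a\in P$ we have
\[
\pi\tau_{x+y}a=a+t(\tau_xa-a),\qquad\text{where }t=\frac{q(x)}{q(x)+q(y)}.
\]

If $v(q(x))<v(q(y))$, then $t$ has residue $1$, so $r(\tau_{x+y})=r(\tau_x)$. By \eqref{eq:sep}, the same strict inequality holds for $v_y$. Thus $(ux)^{-1}u(x+y)$ is congruent to $1$ with respect to $w_y$, and $\rho(\tau_{x+y})=\rho(\tau_x)$.

If $v(q(x))>v(q(y))$, then $t$ has residue $0$, so $r(\tau_{x+y})=1$. In the same way as before, $\rho(\tau_{x+y})=\rho(\tau_y)=1$.

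Hence $\rho=\bar\rho\circ r$ on $\Or(V)$. Comparing linear parts gives $\chi=\chi_{v,P}$. Moreover, the natural map $\Omega(V)\to M$ factors through $\bar K^1$. So the surjection \eqref{eq:orth} has a left inverse, and is an isomorphism.
\end{proof}

\subsection{The generic symbol algebra}
Let $k=\overline{\mathbb{F}}_p$ with $p\nmid n$, and let $\omega\in k$ be a primitive $n$th root of unity. Let $D$ be the division ring of fractions of the $k$-algebra generated by $X^{\pm1},Y^{\pm1}$ subject to $XY=\omega YX$. It has degree $n$ over $F=k(X^n,Y^n)$.

Each primitive vector $\gamma\in\Z^2$ determines a monomial valuation $w_\gamma$ of $D$ with $(w_\gamma(X),w_\gamma(Y))=\gamma$. Its residue algebra is a rational function field $k(t)$, on which $D^\times$ acts through $\operatorname{Gal}(k(t)/k(t^n))$.

\begin{prop}
The residue homomorphisms of the valuations $w_\gamma$ induce an isomorphism
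\[
\Ho_1(\SL_1(D),\Zn)\cong\bigoplus_{\gamma}\big(k(t)^\times/k(t^n)^\times\big)\otimes\Zn.
\]
\end{prop}

\begin{proof}
We first show that every active valuation $w$ is one of the $w_\gamma$. It is nontrivial on $F$, and it is trivial on the torsion group $k^\times$. As $\bar F$ is not algebraically closed, Abhyankar's inequality shows that $\bar F$ has transcendence degree $1$ over $k$ and that $\Gamma_w$ has rational rank $1$. By Tsen's theorem $\bar D$ is commutative, so $X$ and $Y$ are not both units. After a monomial change of variables from $\SL_2(\Z)$, we may assume that $w(X)=0<w(Y)$. Conjugation by $Y$ does not fix the residue of $X$, which is therefore transcendental over $k$. So $w$ is trivial on $k(X)$, and it is the $Y$-adic valuation.

Next, write $s\in\SL_1(D)$ as $fg^{-1}$, where $f,g$ are Laurent polynomials in $X,Y$. For all but finitely many $\gamma$, the initial forms of $f$ and $g$ are monomials. The residue of $s$ is then a monomial in $t$, whose $n$th power lies in $k(t^n)$. So the map takes values in the direct sum.

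After tensoring with $\Lambda$, the summand indexed by $\gamma$ has nonzero $\chi$-eigenspace only if $\chi$ is nontrivial and is trivial on the units of $w_\gamma$. In that case $w(\chi)=w_\gamma$, since $w_\gamma$ has rank one. By Theorem \ref{thm:main} the map is bijective on all eigenspaces, and Proposition \ref{prop:lg} completes the proof.
\end{proof}

\subsection{Primes dividing the degree}\label{sec:degree}
Let $\mathbb{H}$ be the algebra of real quaternions, and let $F$ be any extension of $\R$ for which $D=\mathbb{H}\otimes_\R F$ is a division algebra. A valuation ring $\OO$ of $D$ contains $\SL_1(\mathbb{H})=S^3$, which generates $\mathbb{H}$ additively. Hence $\OO=\mathbb{H}\otimes_\R(\OO\cap F)$ and $\bar D=\mathbb{H}\otimes_\R\bar F$. So no valuation is active, and every $\partial_w$ is trivial. By Corollary \ref{cor:inj}, $\Ho_1(\SL_1(D),\Z)$ is a $2$-primary torsion group.

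This group need not be zero. Let $F$ be the function field of the real algebraic sphere $S^3$. Then $\SL_1(D)$ is the group of rational maps from $S^3$ to itself, under pointwise multiplication. By resolution of singularities, finitely many such maps become regular along the real points of a suitable smooth projective model of $F$. These points form a closed $3$-manifold, so each map has a degree modulo $2$.

This degree is the parity of the number of real points in a general fibre, and so it does not depend on the model. It is additive, because the generator of $\Ho^3(S^3,\Z/2)$ is primitive. The identity map has degree $1$. We thus obtain a surjection $\SL_1(D)\to\Z/2$, which shows that the inversion of $n$ cannot be omitted from Corollary \ref{cor:inj}.

\end{document}
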